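\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\h}{{\sf h}}
\newcommand{\hr}{{\sf r}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{{\rm X}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\tr}{{\rm tr}\,}
\renewcommand{\div}{{\rm div}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Tangent cones along geodesics in $\RCD(K,N)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the regular set of a Ricci limit space need not be convex, and that the tangent cones at interior points of a geodesic need not be homeomorphic, even without collapse. We also find the optimal exponent in the H\"older continuity theorem of Colding--Naber and Deng: it is $1/(N-1)$ for every integer $N\geq7$.
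\end{abstract}

\tableofcontents

\section{Main results and comments}

We study how the small-scale geometry of an $\RCD(K,N)$ space $(\X,\sfd,\mm)$, $N<\infty$, can change along a geodesic. Geodesics are always minimizing and have unit speed. A point is \emph{regular} if all its tangent cones are isometric to the same Euclidean space. A \emph{Ricci limit space} is a pointed Gromov--Hausdorff limit of complete $n$-manifolds with a common lower Ricci bound $K$; equipped with a limit measure, it is an $\RCD(K,n)$ space.

In an Alexandrov space the tangent cones at interior points of a geodesic are all isometric, and the regular set is convex, by a theorem of Petrunin \cite{Pet98}. Under a lower Ricci bound the basic result is due to Colding and Naber \cite{CN12}. Carrying it over to $\RCD$ spaces was one of the motivations given by Gigli and Tamanini \cite{GT18,GT21} for their second order differentiation formula, and they named the lack of Jacobi fields as a further obstacle. The extension was achieved by Deng \cite{Deng}:

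\begin{Theorem}[\cite{CN12,Deng}]\label{thm:CN}
There are $C,\alpha>0$, depending only on $N$, such that for every geodesic $\gamma:[-2,2]\to\X$ in an $\RCD(-1,N)$ space
\[
\sfd_{GH}\big(B_r(\gamma_s),B_r(\gamma_t)\big)\leq C\,r\,|t-s|^{\alpha}\qquad\forall s,t\in[-1,1],\ r\in(0,1].
\]
\end{Theorem}

It follows that the regular points form a closed subset of the interior of any geodesic. It also follows that almost every pair of points is joined by a geodesic whose interior is regular, and that the dimension is constant almost everywhere; for $\RCD$ spaces the latter was first proved by Bru\`e and Semola \cite{BS20}. For Ricci limits, Kapovitch and Li \cite{KL18} showed that tangent cones taken at the same scales along a limit geodesic have the same dimension, and Ren \cite{Ren} recently showed that all regular points have the same dimension.

As far as we know, three questions have remained open. Is the regular set convex? Are the tangent cones along a geodesic homeomorphic? What is the best exponent $\alpha$? Our first result answers the first question, and shows that closedness is the only restriction on the set of regular times.

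\begin{Theorem}\label{thm:convex}
Let $E\subset\R$ be closed. There are a limit $\X$ of complete $6$-manifolds with $\Ric\geq-1$, bi-Lipschitz to $\R^4$, and a geodesic $\gamma:\R\to\X$ such that $\gamma$ is the only geodesic joining any two of its points, and $\gamma_t$ is regular if and only if $t\in E$.
\end{Theorem}

For $E=\{0,1\}$ we get two regular points joined by a unique geodesic with no regular point in its interior. The second question also has a negative answer. Let $Z:=S^3\times S^2$, let $Z_1$ be obtained from $Z$ by collapsing one sphere $\{p\}\times S^2$ to a point, and write $C(\cdot)$ for the cone.

\begin{Theorem}\label{thm:top}
Let $E\subset\R$ be closed. There are a non-collapsed limit $\X$ of complete $7$-manifolds with $\Ric\geq-1$ and a geodesic $\gamma:\R\to\X$ such that the tangent cone at each $\gamma_t$ is unique, and is homeomorphic to $\R\times C(Z_1)$ if $t\in E$ and to $\R\times C(Z)$ if $t\notin E$. These two spaces are not homeomorphic.
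\end{Theorem}

In particular no calculus of Jacobi fields can produce homeomorphisms between the tangent cones along every geodesic.

As for the exponent, Colding and Naber obtain the rate $|t-s|^{1/2}$ away from a set of small measure, and give an example excluding every $\alpha>1/2$. For the Gromov--Hausdorff distance their argument gives $\alpha=\frac1{2(1+2n)}$. The optimal exponent lies in between, and it does depend on the dimension:

\begin{Theorem}\label{thm:holder}
\emph{(i)} If $N>6$, Theorem \ref{thm:CN} holds with $\alpha=\frac1{N-1}$.

\emph{(ii)} For every integer $n\geq3$ there are $c>0$, complete $n$-manifolds $M_i$ with $\Ric\geq-1$, geodesics $\gamma^i:[-2,2]\to M_i$ and positive $r_i,t_i\to0$ such that
\[
\sfd_{GH}\big(B_{r_i}(\gamma^i_0),B_{r_i}(\gamma^i_{t_i})\big)\geq c\,r_i\,t_i^{1/(n-1)}.
\]
\end{Theorem}

Some remarks on the statements are in order.
\begin{itemize}
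\item[-] The space in Theorem \ref{thm:convex} is collapsed. At the points $\gamma_t$, $t\notin E$, some tangent cones are Euclidean and others are not. Points of this kind were first found by Menguy \cite{Men01}; the new feature is that they can be reached from regular points in the interior of a geodesic.
\item[-] Products with $\R^k$ give Theorems \ref{thm:convex} and \ref{thm:top} in all higher dimensions.
\item[-] Theorem \ref{thm:holder}(i) improves on Theorem \ref{thm:CN} also for smooth manifolds, and its proof does not use Theorem \ref{thm:CN}. For $N\leq6$ it gives every $\alpha<1/5$, by increasing $N$. We do not determine the best exponent in that range.
\item[-] Theorem \ref{thm:holder}(ii) concerns balls at positive scales. We do not claim that $1/(N-1)$ is optimal for tangent cones alone.
\end{itemize}

\section{Strategy of the proofs}

\subsection{What a lower Ricci bound controls}

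This subsection is only motivation. The key estimate of \cite{CN12} bounds the Hessian of a smoothed distance function in $L^2$ of a thin tube around $\gamma$. This Hessian is the rate at which the $(N-1)$-dimensional cross-section of the tube is deformed. A deformation of size one, confined to a region of relative size $\lambda$ and carried out in time $\tau$, costs $\lambda^{N-1}/\tau$. So a bounded cost allows $\lambda\sim\tau^{1/(N-1)}$, and it also allows a piece of topology to shrink to a point in finite time.

To realize such deformations we must turn an integral bound into a pointwise curvature bound. We do so by solving a Poisson equation for the coefficient of $\d t^2$. Theorem \ref{thm:convex} rests on a different mechanism: a fixed amount of decay of the weight of $\mm$ can either be spread thinly over all scales or be concentrated on a sparse set of scales, and passing from one distribution to the other has bounded cost.

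\subsection{Metrics with a lapse: curvature formulas}

Let $g=\omega^2\d t^2+G_t$ on $\R\times Y$, with $\omega$ a positive function. Put $\nu:=\omega^{-1}\partial_t$ and $\Pi:=\frac1{2\omega}G_t^{-1}\partial_tG_t$. For $e$ tangent to $Y$ the Gauss, Codazzi and Riccati equations give
\begin{equation}\label{eq:adm}
\begin{split}
\Ric(\nu,\nu)&=-\nu(\tr\Pi)-|\Pi|^2-\omega^{-1}\Delta\omega,\\
\Ric(\nu,e)&=(\div\Pi-\d\,\tr\Pi)(e),\\
\Ric(e,e)&=\Ric_{G_t}(e,e)-\omega^{-1}\Hess\omega(e,e)-G_t\big((\omega^{-1}\partial_t\Pi+(\tr\Pi)\Pi)e,e\big),
\end{split}
\end{equation}
where the operators on the right are those of $G_t$.

Let $(k_s)$ be a smooth family of metrics with $\Ric>0$ on a closed manifold, all with the same volume form. Then $A:=\frac12k_s^{-1}\partial_sk_s$ is trace-free. We define
\[
\kappa:=|A|^2+2\,\Ric^{-1}(\div A,\div A),
\]
and write $\bar\kappa$ for its mean value. The function $\kappa$ does not change if all the $k_s$ are scaled by the same constant, and
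\begin{equation}\label{eq:kappa}
-x^2|A|^2+2x\,\div A(e)+\tfrac12\Ric_{k_s}(e,e)\geq-x^2\kappa\qquad\text{for all }x\in\R\text{ and all vectors }e.
\end{equation}

\subsection{Passing to the limit near the axis}\label{sec:axis}

The spaces in Theorems \ref{thm:convex} and \ref{thm:top} are completions of metrics $g\geq\d t^2$ on $\R\times(0,\infty)\times Y$, with $Y$ closed and first two coordinates $(t,\rho)$. The following will hold uniformly for these metrics, for their approximations, and for their blow-ups at $\rho=0$. For small $\rho_1$, every point of $\{\rho\leq\rho_1\}$ is within $C\rho_1$ of $\{\rho=\rho_1\}$. On this hypersurface the slices $\{t={\rm const}\}$ have diameter at most $C\rho_1$, and $|\partial_t|\leq1+o(1)$ as $\rho_1\to0$.

A curve of bounded length meeting $\{\rho\leq\rho_1\}$ can therefore be replaced, between its first and last visit, by a curve in $\{\rho=\rho_1\}$, at a cost $o(1)$. This has two consequences. The completion adds one point $\gamma_t$ for each $t\in\R$, and $\gamma$ is a geodesic. Moreover, two sequences of such metrics that are $(1+o(1))$-bi-Lipschitz to each other on compact subsets of $\{\rho>0\}$ have the same pointed Gromov--Hausdorff limits.

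\section{The examples}

Fix a smooth $\chi:\R\to[0,\frac12]$ with zero set $E$ and $|\chi'|,|\chi''|\leq1$. Our lower Ricci bounds will not depend on $E$. By scaling it is thus enough to prove Theorems \ref{thm:convex} and \ref{thm:top} with $\Ric\geq-C$. A dot denotes the derivative $\rho\,\partial_\rho$.

\subsection{The regular set: proof of Theorem \ref{thm:convex}}

As in \cite{Men01,PW22,HNW}, a small sphere fibre plays the role of a weight. Put
\[
H(\rho):=-10(1+\rho^2)^{-1/20},\qquad B:=\dot H=\rho^2(1+\rho^2)^{-21/20}.
\]
With $y:=(1+\rho^2)^{-1}$ one computes
\[
\dot B=(2.1\,y-0.1)B,\qquad 2\ddot B+\dot B+B=(17.22\,y^2-7.14\,y+0.92)B.
\]
The last polynomial is larger than $1/6$, and $5\dot B+B\geq0$. Hence
\begin{equation}\label{eq:B}
|\dot B|+|\ddot B|\leq CB,\qquad 2\ddot B+\dot B+B\geq B/6,\qquad 2\ddot B+6\dot B+2B\geq B/6.
\end{equation}
For a small $\delta>0$ and $J\in\mathbb N\cup\{\infty\}$ define
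\[
b_0:=\delta\int_0^JH(e^{s^2}\rho)\,\d s,\qquad b_1:=\delta\sum_{j=1}^JH(e^{j^2}\rho),\qquad b:=(1-\chi(t)^2)b_0+\chi(t)^2b_1,
\]
and $\beta_i:=\dot b_i$, $\beta:=\dot b$. Unless stated otherwise, constants do not depend on $J$ or $\delta$.

By superposition, \eqref{eq:B} holds for $\beta_0,\beta_1$ and $\beta$. From $B\leq\min\{\rho^2,\rho^{-1/10}\}$ we get $0\leq\beta_i\leq C\delta$. Since $H$ is monotone with values in $[-10,0]$, the sum and the integral satisfy $|b_1-b_0|\leq10\delta$. Using also $\beta\geq\frac34\beta_0+\chi^2\beta_1$, we obtain
\begin{equation}\label{eq:bt}
|b_t|+|b_{tt}|+|\beta_{tt}|\leq C,\qquad|\beta_t|+|\dot\beta_t|\leq C\chi(\beta_0+\beta_1)\leq C\sqrt\beta.
\end{equation}
Let $f:=\rho e^{-2\beta}$, $w:=e^b\leq1$, and consider on $\R\times\R^3$ the metric
\[
g_J:=\d t^2+\d\rho^2+f^2g_{S^2}.
\]
It is uniformly bi-Lipschitz to the Euclidean metric. For finite $J$, the functions $b,\beta$ are smooth in $(t,\rho^2)$ and $\beta(t,0)=0$. So $g_J+\eps^2w^2g_{S^2}$ is a smooth complete metric on $\R^4\times S^2$.

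Its Ricci tensor is block diagonal. For $i,j\in\{t,\rho\}$ we have $\Ric_{ij}=-2f_{ij}/f-2w_{ij}/w$. By \eqref{eq:B} and \eqref{eq:bt}, if $\delta$ is small then $\Ric_{tt}\geq-C$ and
\begin{align*}
\tfrac12\rho^2\Ric_{\rho\rho}&=2\ddot\beta+\dot\beta+\beta-4\dot\beta^2-\beta^2\geq\beta/8,\\
\tfrac12\rho\,|\Ric_{t\rho}|&=\big|2\dot\beta_t+(1-4\dot\beta)\beta_t-\beta b_t\big|\leq C\sqrt\beta.
\end{align*}
Thus this block is bounded below by $-C\,\d t^2$. On the first sphere, with $\nabla,\Delta$ taken in the flat $(t,\rho)$-plane, the Ricci curvature is
\[
\frac{1-|\nabla f|^2}{f^2}-\frac{\Delta f}f-2\frac{\la\nabla f,\nabla w\ra}{fw}\geq\frac{2\ddot\beta+6\dot\beta+2\beta-C\beta^2}{\rho^2}-C\geq-C.
\]
On the second sphere it equals $(\eps w)^{-2}$ plus a term that is bounded for fixed $J$, since $\beta\leq C_J\rho^2$. It is therefore positive for $\eps=\eps_J$ small, and we take $\eps_J\to0$. By Section \ref{sec:axis} these manifolds converge to $\X:=(\R^4,g_\infty)$. Since $g_\infty\geq\d t^2+\d\rho^2$, the axis $\gamma$ is the only geodesic between two of its points.

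Now let $J=\infty$. As $\rho\to0$ we have $\beta_0(\rho)\leq C\int_0^\infty e^{-|s^2+\log\rho|/10}\,\d s\to0$. If $t\in E$, it follows that $\beta\to0$ at $(t,0)$, so every tangent cone at $\gamma_t$ is $\R^4$. If $t\notin E$, take the scales $r_j=e^{-j^2}$. Then $\beta_1(r_j\rho)\to\delta B(\rho)$ locally uniformly in $\rho>0$, and the corresponding tangent cone is $\R^4$ with the smooth metric
\[
\d t'^2+\d\rho^2+\rho^2e^{-4\delta\chi(t)^2B(\rho)}g_{S^2}.
\]
At the origin its $\R^3$ factor has curvature $12\delta\chi(t)^2\neq0$. Hence $\gamma_t$ is not regular. Along the scales $\sqrt{r_jr_{j+1}}$, instead, $\beta\to0$ and the tangent cone is $\R^4$. \qed

\subsection{Change of topology: the cross-sections}

The first lemma is a standard doubly warped product construction (compare \cite{SY91}). We write $k^\eta:=g_{S^3}+\eta^2g_{S^2}$.

\begin{Lemma}\label{lem:fill}
There is $c_0\in(0,\frac12)$ such that, for all small $\eta>0$, the manifold $\R^4\times S^2$ carries a complete metric with $\Ric\geq0$ whose end is isometric to the end of the cone $\d\rho^2+c_0^2\rho^2k^\eta$.
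\end{Lemma}
\begin{proof}
Let $R$ be large and $c_0:=1/(R+2)$. Take $\phi$ smooth and concave, equal to $\sin\rho$ on $[0,1]$ and to $c_0(\rho+R)$ for $\rho\geq2$. Let $W-R$ be a fixed smooth, even, convex, positive function equal to $\rho$ for $\rho\geq1$. The Ricci eigenvalues of $\d\rho^2+\phi^2g_{S^3}+(\eta c_0W)^2g_{S^2}$ are
\begin{gather*}
-\frac{3\phi''}\phi-\frac{2W''}W,\qquad-\frac{\phi''}\phi+\frac{2(1-\phi'^2)}{\phi^2}-\frac{2\phi'W'}{\phi W},\\
\frac{(\eta c_0)^{-2}-W'^2}{W^2}-\frac{W''}W-\frac{3\phi'W'}{\phi W}.
\end{gather*}
On $[0,1]$ the first two are at least $3-C/R$. For $\rho\geq1$ they are non-negative, because $W''=0$, $W'/W\leq\phi'/\phi$ and $\phi'^2\leq\cos^21<\frac12$. The third is at least $((\eta c_0)^{-2}-C_R)W^{-2}$.
\end{proof}

\begin{Lemma}\label{lem:family}
For small $\eta>0$ there is a smooth family $(k_s)_{s\in[0,1)}$ of metrics on $Z$, with the same volume form and $\Ric\geq20$, such that:
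\begin{itemize}
\item[(i)] $k_0=c_1^2k^\eta$ for some $c_1\leq c_0$;
\item[(ii)] $\sup_s\bar\kappa<\infty$;
\item[(iii)] as $s\to1$, $(Z,k_s)$ converges to a metric space homeomorphic to $Z_1$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $g$ be the round metric of $S^3$ and $z$ the distance from $p$. For $\sigma\in[0,1)$ put $U:=1-\sigma\cos z$. With respect to $g$ we have $\Hess U=(1-U)g$ and $|\nabla U|^2\leq U(2-U)$. Consider
\[
k:=U^{-1/2}g+\eta^2U^{1/2}g_{S^2}.
\]
Let $l:=\frac14\log U$. By the formulas for conformal changes and warped products, the Ricci tensor of $k$ in the directions of $S^3$ is
\[
2g-\Hess l-5\,\d l^2+(\Delta l+|\nabla l|^2)g=\Big(2+\frac{1-U}{2U}-3|\nabla l|^2\Big)g-\d l^2\geq\frac74\,g.
\]
In the directions of $S^2$ it is at least $(\eta^{-2}-C)U^{-1/2}k$. So $\Ric_k\geq U^{1/2}k$ for small $\eta$.

To make this bound uniform, let $V:=U^{1/2}$ and $q:=|\nabla U|_g^2/(8U)\in[0,\frac14]$. The $k$-Hessian of $V$ has eigenvalue $\frac{1-U}2-q$ along $S^3$ and $q$ along $S^2$, and $|\nabla V|_k^2=2Vq$. Hence $\Hess_kV$ is bounded, and on $\{U\leq\frac13\}$ it is non-negative with trace at least $\frac14$. The metric $\tilde k_\sigma:=e^{-2cV}k$ has Ricci tensor
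\[
\Ric_k+3c\,\Hess_kV+3c^2\,\d V^2+\big(c\Delta_kV-3c^2|\nabla V|_k^2\big)k.
\]
Treating $\{U\leq\frac13\}$ and $\{U\geq\frac13\}$ separately, we see that for small $c>0$ this is bounded below by a positive multiple of $\tilde k_\sigma$, uniformly in $\sigma$.

We have $U\asymp1-\sigma+z^2$. As $\sigma\to1$ the metrics converge smoothly away from $\{p\}\times S^2$, while $\{z\leq z_0\}$ has diameter at most $C(1-\sigma+z_0^2)^{1/4}$. So the limit is homeomorphic to $Z_1$, and the volumes converge to a positive number.

The tensor $\tilde A:=\frac12\tilde k_\sigma^{-1}\partial_\sigma\tilde k_\sigma$ satisfies $|\tilde A|\leq CU^{-1}$ and $|\nabla\tilde A|\leq CU^{-5/4}$, and the volume density is comparable to $U^{-1/4}$. Hence
\begin{equation}\label{eq:H1}
\int_Z|\tilde A|^2+|\nabla\tilde A|^2\leq C\int_0^\pi(1-\sigma+z^2)^{-11/4}z^2\,\d z\leq C(1-\sigma)^{-5/4}.
\end{equation}
Multiply $\tilde k_\sigma$ by a constant depending on $\sigma$, bounded above and below, so that the total volume is constant, $\Ric\geq20$ and (i) holds. This subtracts from $\tilde A$ the multiple of the identity that makes the mean of its trace zero, so \eqref{eq:H1} persists.

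Finally solve $\Delta v=\tr\tilde A$ and pull the metrics back by the flow of $-\nabla v$. The volume form becomes constant. The new tensor is the pull-back of $A=\tilde A-\Hess v$, and
\[
\div A=\div\tilde A-\d\,\tr\tilde A-\Ric(\nabla v,\cdot).
\]
Bochner's formula gives $\int|\Hess v|^2+\Ric(\nabla v,\nabla v)=\int(\tr\tilde A)^2$. So $\bar\kappa\leq C(1-\sigma)^{-5/4}$ for the parameter $\sigma$, and (ii) holds for the parameter $s:=1-(1-\sigma)^{3/8}$.
\end{proof}

\subsection{Change of topology: proof of Theorem \ref{thm:top}}

We vary the cross-section very slowly in $\log\rho$, following Colding and Naber \cite{CN13}. The new ingredient is the lapse, which absorbs the unbounded function $\kappa$.

\medskip\noindent\emph{The lapse.} Let $P_\tau$ be the heat flow of $k_s$. Since $\Ric\geq20$, the spectral gap is at least $20$ and the heat kernel at time $\frac12$, relative to the normalized volume, is bounded. Hence $|P_\tau\kappa-\bar\kappa|\leq Ce^{-20\tau}\bar\kappa$ for $\tau\geq1$. Also $P_\tau\kappa\geq0$ for all $\tau$. Therefore $\int_0^\infty e^{12\tau}(P_\tau\kappa-\bar\kappa)\,\d\tau\geq-C\bar\kappa$, and applying $\Delta+12$ to this function gives $\bar\kappa-\kappa$. Adding a constant and using Lemma \ref{lem:family}(ii), we get functions $\psi_s$, smooth in $s\in[0,1)$, with
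\begin{equation}\label{eq:psi}
\psi_s\geq0,\qquad(\Delta_{k_s}+12)\psi_s+\kappa\leq C.
\end{equation}

\medskip\noindent\emph{The metric.} Let $M(s)$ be an increasing bound, over $s'\leq s$, for the $C^2(k_{s'})$ norms of $A$, $\psi_{s'}$ and their first two derivatives in $s'$. Put $\ell:=\log(1/\rho)$ and let $\ell_0$ be large. Call a smooth $\zeta:[\ell_0,\infty)\to[0,1)$ \emph{admissible} if it vanishes near $\ell_0$ and
\[
|\zeta'|+|\zeta''|\leq1/\ell,\qquad M(\zeta(\ell))\leq\log\ell.
\]
For such a $\zeta$ set $s:=\zeta(\ell)(1-\chi(t))$, $a:=\ell^{-1/2}$, and
\[
g:=\omega^2\d t^2+\d\rho^2+\rho^2e^{-2a}k_s,\qquad\omega:=1+\rho^2s_t^2\,\psi_s\geq1.
\]

We write $O^*(x)$ for a quantity bounded by $C(\log\ell)^Cx$, uniformly in $\zeta$. In a slice $\{t={\rm const}\}$, the level sets of $\rho$ have shape operator $\rho^{-1}((1-\dot a){\rm Id}+\dot sA)$, where $\dot a=\frac12\ell^{-3/2}$ and $|\dot s|+|\ddot s|\leq C/\ell$. The slice itself has $\Pi=\omega^{-1}s_tA$, which is trace-free and vanishes on $\partial_\rho$. We apply \eqref{eq:adm} first in the variable $\rho$, with lapse $1$, and then in $t$. In the second step the last two terms of the third line of \eqref{eq:adm} are $O^*(1)$ on unit vectors. For $e$ tangent to $Z$, with $|e|$ its $k_s$-norm, we find
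\begin{align*}
\Ric(\rho\partial_\rho,\rho\partial_\rho)&=5(\dot a+\ddot a-\dot a^2)-\dot s^2|A|^2+O^*(\rho^2)\geq2\ell^{-3/2},\\
\Ric(\rho\partial_\rho,e)&=O^*(\ell^{-1})|e|,\\
\Ric(\rho\partial_\rho,\nu)&=-\omega^{-1}s_t\dot s|A|^2=O^*(\ell^{-1}),\\
\Ric(e,e)&\geq\Ric_{k_s}(e,e)-5|e|^2,\\
\Ric(\nu,e)&=s_t\,\div A(e)+O^*(\rho^2)|e|,\\
\Ric(\nu,\nu)&=-s_t^2\big(|A|^2+(\Delta_{k_s}+12)\psi_s\big)+O^*(\ell^{-1/2}).
\end{align*}
Take $v=x\nu+y\rho\partial_\rho+e$. The mixed terms containing $y$ are at most $\ell^{-3/2}y^2+O^*(\ell^{-1/2})(x^2+|e|^2)$. Since $\frac12\Ric_{k_s}\geq10$, for $\ell_0$ large \eqref{eq:kappa} and \eqref{eq:psi} give
\[
\Ric(v,v)\geq-x^2\Big(s_t^2\big(\kappa+(\Delta_{k_s}+12)\psi_s\big)+1\Big)\geq-Cx^2.
\]

Where $\zeta$ vanishes identically, $g=\d t^2+\d\rho^2+\phi(\rho)^2k^\eta$ with $\phi=c_1\rho e^{-a}$. Any metric of this form with $\phi$ concave and $0\leq\phi'\leq c_0$ has $\Ric\geq0$, and our $\phi$ is strictly concave with $0<\phi'<c_1$. We can thus extend $g$ to all large $\rho$, keeping the lower Ricci bound.

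\medskip\noindent\emph{Approximation.} Fix an admissible $\zeta$ that increases to $1$, and let $\X$ be the completion of the resulting metric. Since $\int^\infty\d\ell/\ell=\infty$, there are admissible $\zeta_i$ that equal $\zeta$ for $\ell\leq i$ and vanish for large $\ell$. In the latter region we bend $\phi$, keeping it concave, so that it is linear with slope $c_0$ near its zero. We then replace the tip of this cone by a very small copy of the manifold of Lemma \ref{lem:fill}.

This gives smooth complete $7$-manifolds with $\Ric\geq-C$. They converge to $\X$ by Section \ref{sec:axis}, and there is no collapse because the metrics are eventually constant on compact subsets of $\{\rho>0\}$.

\medskip\noindent\emph{Tangent cones.} Blow $\X$ up at $\gamma_t$ by a factor $1/r$. On a compact subset of $\{\rho>0\}$ the parameter $s$ varies by $O(1/|\log r|)$, while $|A|=O(\log|\log r|)$, $\omega\to1$ and $a\to0$. So the rescaled metric is $(1+o(1))$-bi-Lipschitz there to that of $\R\times C(Z,k_{s(t,r)})$. As $r\to0$ we have $s(t,r)\to1-\chi(t)$, which equals $1$ exactly when $t\in E$. By Lemma \ref{lem:family}(iii) the tangent cones are as stated.

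The points at which $\R\times C(Z)$ is not a homology manifold form a line. Near its singular point $Z_1$ is a cone over $S^2\times S^2$, so for $\R\times C(Z_1)$ these points fill a half-plane. The two spaces are therefore not homeomorphic. \qed

\subsection{Optimality of the exponent: proof of Theorem \ref{thm:holder}(ii)}

Let $d:=n-1$. Fix a smooth function $\varphi$ on $[0,\infty)$, equal to $z^2$ near $0$ and supported in $[0,1)$. For small $\lambda>0$ consider on $S^d$, with $z\in[0,\pi]$, the metrics
\[
k_\sigma:=e^{2(d-1)\sigma\varphi(z/\lambda)}\d z^2+e^{-2\sigma\varphi(z/\lambda)}f_\lambda^2\,g_{S^{d-1}},\qquad f_\lambda(z):=\tfrac12\Big(\sin z+\lambda\tanh\frac{\sin z}\lambda\Big).
\]
They are smooth and have the same volume form, and $k_0$ has positive curvature because $f_\lambda$ is strictly concave.

As $\lambda\to0$, the metric $\lambda^{-2}k_\sigma$ converges smoothly near $z=0$ to a metric $\hat k_\sigma$ on $\R^d$, given by the same formula with $\varphi(z)$ and $f(z)=\frac12(z+\tanh z)$. The sectional curvatures of $\hat k_0$ lie in $(0,1]$, because $-f''=\tanh z/\cosh^2z\leq f$ and $1-f'^2\leq\tanh^2z\leq f^2$. The curvature of $\hat k_\sigma$ at the origin is $1+2(d+2)\sigma$.

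Fix $\sigma_0>0$ so that $\hat k_\sigma$ has positive curvature for $0\leq\sigma\leq\sigma_0$. For small $\lambda$ the same is true of $k_\sigma$. By scale invariance $\kappa$ is bounded, and it is supported in $\{z\leq\lambda\}$. Hence $\bar\kappa\leq C\lambda^d$.

Let $\tau:=C_1\lambda^d$. Let $\sigma(t)$ increase smoothly from $0$ to $\sigma_0$ on $[0,\tau]$, with $\sigma'\leq2\sigma_0/\tau$, and be constant elsewhere. Then $\int\sigma'^2\bar\kappa\,\d t\leq C/C_1$. If $C_1$ is large, there is a smooth $\vartheta:\R\to[\frac12,1]$, equal to $1$ for $t\leq0$ and constant for $t\geq2$, with $|\vartheta'|\leq1$ and
\[
d\,\vartheta''/\vartheta+\sigma'^2\bar\kappa\leq\tfrac12.
\]
Indeed, solve the equation with right-hand side $0$ up to $t=1$, and flatten the solution on $[1,2]$. Let $\psi(t,\cdot)$ be the solution with zero mean of $\Delta\psi=-\vartheta^2\sigma'^2(\kappa-\bar\kappa)$. On $\R\times S^d$ put
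\[
g:=(1+r^2\psi)^2\d t^2+r^2\vartheta^2k_{\sigma(t)}.
\]
By \eqref{eq:adm}, for fixed $\lambda$ and $r\to0$,
\begin{gather*}
\Ric(\nu,\nu)=-d\,\vartheta''/\vartheta-\sigma'^2|A|^2+\sigma'^2(\kappa-\bar\kappa)+O(r^2),\\
\Ric(\nu,e)=\sigma'\div A(e)+O(r^2)|e|,\qquad\Ric(e,e)=\Ric_{k_\sigma}(e,e)+O(r^2)|e|^2.
\end{gather*}
By \eqref{eq:kappa}, $\Ric\geq-1$ for small $r$.

Take a geodesic from $\{t=-3\}$ to $\{t=3\}$, parametrized so that $\gamma_0\in\{t=0\}$. It meets $\{t=\tau\}$ at a time $\tau'$, and $\tau'\to\tau$ as $r\to0$. Rescaled by $1/r$, the balls of radius $10r$ around $\gamma_0$ and $\gamma_{\tau'}$ converge, up to subsequences, to balls of radius $10$ in $\R\times(S^d,k_0)$ and in $\R\times(S^d,\vartheta(\tau)^2k_{\sigma_0})$. The second ball contains the unit ball around a pole $z=0$.

We claim that these two limit balls are at Gromov--Hausdorff distance at least $c\lambda$, with $c>0$ independent of $\lambda$ and of the centres. If not, rescale by $1/\lambda$ around that pole and let $\lambda\to0$. We obtain a distance-preserving map from $\R\times(\R^d,\hat k_{\sigma_0})$ into a pointed limit of $\R\times(S^d,\lambda^{-2}k_0)$. Such a limit is $\R^n$ or $\R\times(\R^d,\hat k_0)$, so it has sectional curvature at most $1$. A distance-preserving map between Riemannian $n$-manifolds is a local isometry, and $\hat k_{\sigma_0}$ has curvature larger than $1$ at the origin. This contradiction proves the claim.

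Since $\lambda=(\tau/C_1)^{1/(n-1)}$, it remains to take $\lambda_i\to0$ and, for each $i$, a sufficiently small $r$. \qed

\section{The H\"older estimate}

From now on $(\X,\sfd,\mm)$ is $\RCD(-1,N)$ with $N>6$, and $C$ denotes constants depending only on $N$. As in \cite{CN12,Deng}, we move balls along $\gamma$ by the gradient flow of a smoothed distance function; estimates of this type for flows go back to \cite{CDL08}. Two observations yield the optimal exponent. A moving ball stays near a given point only for a short time, which turns $N$ into $N-1$. Moreover, a geodesic can be replaced, at little cost in length, by a random chain whose vertices are spread over balls that grow away from the endpoints.

\subsection{Tools}

Let $\h_t$ be the heat flow and $\hr_t$ its kernel. For $t\leq1$ we have by \cite{JLZ16}
\begin{equation}\label{eq:gauss}
\frac{e^{-\sfd^2(x,y)/3t}}{C\,\mm(B_{\sqrt t}(x))}\leq\hr_t(x,y),\qquad\hr_t(x,y)+\sqrt t\,|\nabla\hr_t(x,\cdot)|(y)\leq\frac{Ce^{-\sfd^2(x,y)/5t}}{\mm(B_{\sqrt t}(x))}.
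\end{equation}
In particular $\hr_t\leq C\hr_{t'}$ for $2t\leq t'\leq3t$, and the uniform distribution on $B_w(x)$ is at most $C\h_{w^2}\delta_x$. The Laplacian comparison \cite{Gig15} gives
\begin{equation}\label{eq:lap}
\h_t\big(\sfd^2(\cdot,y)\big)(x)\leq e^{Ct}\sfd^2(x,y)+Ct.
\end{equation}
Suppose that $b$ is $1$-Lipschitz, $b(z)-b(y)=\sfd(y,z)\leq4$, and $x$ is interior to a geodesic from $y$ to $z$. Then $b(z)-\sfd(\cdot,z)\leq b\leq b(y)+\sfd(\cdot,y)$, with equalities at $x$. So \eqref{eq:lap} and Jensen's inequality give
\begin{equation}\label{eq:cal}
|\h_tb(x)-b(x)|\leq Ct/\min\{\sfd(x,y),\sfd(x,z)\}.
\end{equation}
We also use the following facts.
\begin{itemize}
\item[-] The Bishop--Gromov inequality and the local Poincar\'e inequality \cite{Raj12} hold. Given $x$, almost every $x'$ is joined to $x$ by a unique geodesic \cite{GRS16}. Write $z_\theta$ for its point at distance $\theta\,\sfd(x,x')$ from $x$. If $x'$ has density at most $\Theta$ and $\sfd(x,x')\leq1$, then for $\theta\geq\frac12$ the point $z_\theta$ has density at most $C\Theta$ (measure contraction).
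\item[-] We have $W_2(\h_t\delta_x,\h_t\delta_y)\leq e^t\sfd(x,y)$ \cite{AGS14}. For a test function $f$, the measure $\mathbf\Gamma_2(f)+|\nabla f|^2\mm$ dominates both $|\Hess f|^2\mm$ and $\frac1N(\Delta f)^2\mm$ \cite{Gig18,EKS15}.
\item[-] For a Lipschitz $f\in H^{2,2}(\X)$ and almost every $(x,x')$,
\begin{equation}\label{eq:second}
\big|\la\nabla f,\nabla\sfd_{x'}\ra(x)+\la\nabla f,\nabla\sfd_x\ra(x')\big|\leq\sfd(x,x')\int_0^1|\Hess f|(z_\theta)\,\d\theta,
\end{equation}
where $\sfd_x:=\sfd(x,\cdot)$. This is the second order differentiation formula of \cite{GT18,GT21}, applied on $[0,\frac34]$ with $x'$ fixed and on $[\frac14,1]$ with $x$ fixed; see also \cite{Deng}.
\item[-] A random curve $(x_u)$ whose law is a test plan has a velocity $\dot x_u$. Its norm is the metric speed, and $\frac\d{\d u}\phi(x_u)=\la\nabla\phi,\dot x_u\ra$ for Sobolev $\phi$ \cite{Gig18}. For two independent such curves, almost surely and for almost every $u$,
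\begin{equation}\label{eq:first}
\tfrac\d{\d u}\sfd(x_u,x'_u)=\la\nabla\sfd_{x'_u},\dot x_u\ra+\la\nabla\sfd_{x_u},\dot x'_u\ra.
\end{equation}
Indeed, both partial derivatives exist on the diagonal by independence and Fubini's theorem, and \cite[Lemma 4.3.4]{AGS08} applies to $\pm\sfd$.
\item[-] If $f$ is a test function with bounded Laplacian, then $\nabla f$ has a regular Lagrangian flow $(\Phi_u)_{u\in\R}$. It is a group up to null sets, and $\Phi_u$ pushes $\exp(\int_0^u\Delta f\circ\Phi_v\,\d v)\,\mm$ forward to $\mm$ \cite{AT14,BDS22}.
\end{itemize}

\subsection{The tube around a geodesic: uniform control}

The next lemma is a heat kernel form of estimates in \cite{CN12,Deng}. Let $\gamma:[-2,2]\to\X$ be a geodesic, $r\leq\frac1{10}$, $J:=[-\frac32,\frac32]$ and $V:=\mm(B_r(\gamma_0))$.

\begin{Lemma}\label{lem:tube}
There is a $2$-Lipschitz test function $f$ with bounded Laplacian such that, with $F:=(|\Hess f|^2+|\Delta f|^2)^{1/2}$:
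\begin{itemize}
\item[(i)] for each $w\in(0,2r]$ there is a random curve $(\xi^w_u)_{u\in J}$, whose law is a test plan, such that $\xi^w_u$ has law $\h_{w^2}\delta_{\gamma_u}$ and $\E\int_J|\dot\xi^w_u-\nabla f(\xi^w_u)|^2\,\d u\leq Cr^2$;
\item[(ii)] $V/C\leq\mm(B_r(\gamma_u))\leq CV$ for all $u\in J$;
\item[(iii)] if $\Lambda\geq1$ and $\mathcal T$ is the $3\Lambda r$-neighbourhood of $\gamma([-1,1])$, then
\[
\int_{\mathcal T}F^2\,\d\mm\leq C_\Lambda V/r,\qquad\int_{\mathcal T}(1-|\nabla f|)^+\,\d\mm\leq C_\Lambda rV.
\]
\end{itemize}
\end{Lemma}
\begin{proof}
Let $b:=(4-\sfd(\cdot,\gamma_2))^+$ and $f_a:=\h_ab$ for $a\in(0,r^2]$, so that $|\nabla f_a|\leq e^a$. The curve $u\mapsto\h_{w^2}\delta_{\gamma_u}$ is $e^{w^2}$-Lipschitz for $W_2$ and has bounded densities. By Lisini's theorem \cite{Lis07} it lifts to a test plan with $\E|\dot\xi^w_u|^2\leq e^{2w^2}$. By \eqref{eq:cal},
\[
\E\int_J\la\nabla f_a,\dot\xi^w_u\ra\,\d u=\h_{a+w^2}b(\gamma_{3/2})-\h_{a+w^2}b(\gamma_{-3/2})\geq3-Cr^2.
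\]
Expanding the square, we get
\begin{equation}\label{eq:square}
\E\int_J|\dot\xi^w_u-\nabla f_a|^2+\big(e^{2a}-|\nabla f_a|^2\big)(\xi^w_u)\,\d u\leq Cr^2,
\end{equation}
and both terms are non-negative. This gives (i) for every $a$.

Let $F_a$ be the function $F$ associated with $f_a$. Differentiating $e^{-2a}\h_{3r^2-a}|\nabla f_a|^2$ in $a$ and using the Bochner inequalities, we find
\[
\int_0^{r^2}\h_{3r^2-a}(F_a^2)\,\d a\leq C\,\h_{2r^2}\big(e^{2r^2}-|\nabla f_{r^2}|^2\big).
\]
Evaluate this at $\gamma_u$, integrate over $J$, and use \eqref{eq:square} with $w^2=2r^2$. Since $\hr_{r^2}\leq C\hr_{3r^2-a}$, there is $a$ such that $f:=f_a$ satisfies
\begin{equation}\label{eq:hess}
\int_J\h_{r^2}(F^2)(\gamma_u)\,\d u\leq C.
\end{equation}

For (ii), let $\rho_u:=\hr_{r^2}(\gamma_u,\cdot)$ and $R(u):=\int\rho_u^2\,\d\mm$. By \eqref{eq:gauss}, $R(u)$ is comparable to $1/\mm(B_r(\gamma_u))$, and $\rho_u+r|\nabla\rho_u|\leq CR(u)$. We have
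\[
R(u')-R(u)=\E\int_u^{u'}\la\nabla(\rho_u+\rho_{u'}),\dot\xi^r_v\ra\,\d v,
\]
and $u\mapsto\rho_u$ is continuous in $W^{1,2}$. So $R$ is absolutely continuous, and
\[
R'(u)=2\,\E\la\nabla\rho_u,\dot\xi^r_u-\nabla f\ra-\int\rho_u^2\,\Delta f\,\d\mm.
\]
Hence $|R'|/R\leq Cr^{-1}\E|\dot\xi^r_u-\nabla f|+C\h_{r^2}F(\gamma_u)$. By (i) and \eqref{eq:hess}, the integral of the right-hand side over $J$ is at most $C$. This proves (ii).

Finally, (ii) and \eqref{eq:gauss} give $\int_J\hr_{r^2}(\gamma_u,z)\,\d u\geq r/(C_\Lambda V)$ for $z\in\mathcal T$. So (iii) follows from \eqref{eq:hess} and \eqref{eq:square}.
\end{proof}

\subsection{Random trajectories: change of distance}

Fix $s<t$ in $[-1,1]$ and put
\[
\tau:=t-s,\qquad\eps:=L\,r\,\tau^{1/(N-1)},
\]
where $L\geq1$ is a large constant, chosen at the end and depending only on $N$. The constants $C$ do not depend on $L$. Our goal is $\sfd_{GH}(B_r(\gamma_s),B_r(\gamma_t))\leq C\eps$. The left-hand side is at most $\min\{\tau,2r\}$. We may therefore assume that $\eps\leq\tau$, and that $\eps/r$ is smaller than any given constant depending on $N$. The first assumption gives $r\leq2/L$.

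We shift the parameter and write $\gamma_u$, $\xi^w_u$ for $\gamma_{s+u}$, $\xi^w_{s+u}$, with $u\in[0,\tau]$. By \eqref{eq:lap} there is $C_0\geq1$ such that
\begin{equation}\label{eq:C0}
\P\big(\sfd(\xi^w_u,\gamma_u)\geq C_0w\big)\leq\tfrac1{10}\qquad\text{for all $u$ and $w$.}
\end{equation}
We fix $\Lambda:=4C_0+20$. By Bishop--Gromov and Lemma \ref{lem:tube}(ii),
\begin{equation}\label{eq:vol}
\mm(B_w(y))\geq(w/r)^NV/C\qquad\text{for }y\in\mathcal T,\ w\leq r.
\end{equation}

For $w\in[\eps,r]$, a \emph{$w$-family} is a random curve $(x_u)_{u\in[0,\tau]}$, whose law is a test plan, together with a time $T\in[0,\tau]$ determined by the curve, such that
\begin{itemize}
\item[(a)] $\P(u<T,\ x_u\in\cdot\,)\leq C(r/w)^NV^{-1}\mm$ for every $u$;
\item[(b)] $\int_0^\tau\P(u<T,\ \sfd(x_u,z)\leq\ell)\,\d u\leq C\ell$ for every $z\in\X$ and $\ell\geq w$.
\end{itemize}
Its \emph{error} is $\E\int_0^T|\dot x_u-\nabla f(x_u)|\,\d u$.

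The curve $\xi^w$, with $T=\tau$, is a $w$-family. Property (a) follows from \eqref{eq:gauss} and \eqref{eq:vol}. Property (b) follows from $\E\,\sfd^2(\xi^w_u,\gamma_u)\leq Cw^2$ and Chebyshev's inequality, because $\gamma$ spends time at most $2R$ in any ball of radius $R$. Its error is at most $Cr\sqrt\tau\leq C\eps/L$.

\begin{Lemma}\label{lem:pair}
Let $(x,T)$ and $(x',T')$ be independent $w$-families, with $\sfd(x_u,\gamma_u)\leq\Lambda r$ for $u<T$. Let $\ell\in[w,\Lambda r]$ and $d_u:=\sfd(x_u,x'_u)$. Let $S$ be the minimum of $T$, $T'$ and the first time at which $d_u\geq\ell$. Then
\[
\E\sup_{u\leq S}|d_u-d_0|\leq C\,\frac\eps L\Big(\frac\ell\eps\Big)^{3/2}\Big(\frac\eps w\Big)^{N/2}+\text{the sum of the two errors}.
\]
In particular, if $\ell\leq Cw$ and the errors are at most $C\eps/L$, the left-hand side is at most $C\eps/L$.
\end{Lemma}
\begin{proof}
Let $z_{u,\theta}$ be the point at fraction $\theta$ of the geodesic from $x_u$ to $x'_u$. It lies in $\mathcal T$ for $u<S$. By \eqref{eq:first} and \eqref{eq:second}, for almost every $u<S$
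\[
\big|\tfrac\d{\d u}d_u\big|\leq|\dot x_u-\nabla f|+|\dot x'_u-\nabla f|+\ell\int_0^1F(z_{u,\theta})\,\d\theta.
\]
For $\theta\geq\frac12$ we condition on $x$, and use (a) for $x'$ and measure contraction. This gives
\[
\E\big[1_{\{u<S\}}F^2(z_{u,\theta})\big]\leq\frac{C(r/w)^N}V\int_{\mathcal T}F^2(z)\,\P\big(u<T,\ \sfd(x_u,z)\leq\ell\big)\,\d\mm(z).
\]
For $\theta\leq\frac12$ the same holds with $x$ and $x'$ exchanged. Integrating in $u$ and using (b) and Lemma \ref{lem:tube}(iii), we get
\[
\E\int_0^S\!\!\int_0^1F^2(z_{u,\theta})\,\d\theta\,\d u\leq C\ell\,r^{N-1}w^{-N}.
\]
We conclude by the Cauchy--Schwarz inequality, since $\tau r^{N-1}=(\eps/L)^{N-1}$.
\end{proof}

Let $\Phi$ be the flow of $\nabla f$ and $x_u:=\Phi_u(x)$. Set $T(x):=0$ if $|\nabla f|(x)<\frac12$. Otherwise let $T(x)$ be the first $u$ such that
\[
u=\tau,\qquad\text{or}\qquad\sfd(x_u,\gamma_u)\geq\Lambda r,\qquad\text{or}\qquad\int_0^uF(x_v)\,\d v\geq1.
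\]

\begin{Lemma}\label{lem:flow}
Let $y\in B_{10r}(\gamma_0)$ and $w\in[\eps,r]$, and let $x$ be uniformly distributed in $B_w(y)$. Then $(x_u)$ is a $w'$-family with zero error for every $w'\in[\eps,w]$. With probability at least $1-C\eps/(Lw)$ we have $T=\tau$ and, in the case $y=\gamma_0$, also $\sfd(x_u,\gamma_u)\leq4C_0w$ for all $u\in[0,\tau]$.
\end{Lemma}
\begin{proof}
\emph{Step 1: properties (a) and (b).} Up to time $T$ the Jacobian of the flow lies in $[e^{-1},e]$, so (a) follows from \eqref{eq:vol}. Moreover $|\frac\d{\d u}\log|\nabla f|(x_u)|\leq F(x_u)$. Hence $f(x_u)$ increases at rate at least $(2e)^{-2}$ on $[0,T]$. As $f$ is $2$-Lipschitz, each trajectory spends time at most $C\ell$ in any ball of radius $\ell$ before $T$. This gives (b) for all $\ell$.

\emph{Step 2: most points are tame.} Call $x$ \emph{tame} if $|\nabla f|(x)\geq\frac12$ and $\int_0^TF(x_u)\,\d u<1$. We claim that $x$ is tame with probability at least $1-C\eps/(Lw)$.

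The function $\phi:=(1-|\nabla f|)^+$ satisfies $|\nabla\phi|\leq F$, and its mean on $B_r(y)$ is at most $Cr$. By the Poincar\'e inequality, \eqref{eq:vol} and Lemma \ref{lem:tube}(iii), its mean oscillation on $B_v(y)$ is at most $C(r(r/v)^{N-2})^{1/2}$ for $v\leq r$. Summing over dyadic radii, its mean on $B_w(y)$ is at most $C(r(r/w)^{N-2})^{1/2}$. Since
\[
r(r/\eps)^{N-2}=(\eps/\tau)L^{1-N}\leq L^{1-N},
\]
we get $\P(|\nabla f|(x)<\frac12)\leq C\eps/(Lw)$.

Next, given $z$, consider the times $u$ such that $\Phi_{-u}(z)\in B_w(y)$ and $u<T(\Phi_{-u}(z))$. If $u<u'$ are two of them, the trajectory from $\Phi_{-u'}(z)$ is again in $B_w(y)$ at time $u'-u$, before being stopped. By Step 1, $u'-u\leq Cw$. Changing variables, we deduce
\[
\E\int_0^TF^2(x_u)\,\d u\leq\frac{Cw}{\mm(B_w(y))}\int_{\mathcal T}F^2\,\d\mm\leq C(r/w)^{N-1}.
\]
So $\E\int_0^TF(x_u)\,\d u\leq C(\eps/(Lw))^{(N-1)/2}$, and the claim follows. For tame $x$, we can have $T<\tau$ only if $\sfd(x_T,\gamma_T)=\Lambda r$.

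\emph{Step 3: the case $y=\gamma_0$.} Apply Lemma \ref{lem:pair} to $x$ and an independent copy of $\xi^w$, with $\ell=4C_0w$. Outside a set of $x$ of probability $C\eps/(Lw)$, the point $x$ is tame and the conditional probability of $\sup_{v\leq S}|d_v-d_0|\geq w$ is at most $\frac1{10}$.

Fix such an $x$ and $u\leq T(x)$. By \eqref{eq:C0} there is a realization of $\xi^w$ for which this supremum is less than $w$ and which is within $C_0w$ of $\gamma$ at times $0$ and $u$. For it, $d_v<(C_0+2)w<\ell$ on $[0,S]$, so $S=T(x)$. Hence $\sfd(x_u,\gamma_u)\leq4C_0w<\Lambda r$. In particular $T(x)=\tau$.

\emph{Step 4: general $y$.} Let $k$ be maximal with $2^kw\leq r$. Take independent points $x^i$ uniformly distributed in $B_{2^iw}(y)$, $0\leq i\leq k$, and $x^{k+1}$ uniformly distributed in $B_r(\gamma_0)$. Apply Lemma \ref{lem:pair} to $(x^i,x^{i+1})$, with $\ell=4\cdot2^iw$ for $i<k$ and $\ell=13r$ for $i=k$. The initial distance is at most $\ell-2^iw$. So the probability that it reaches $\ell$ before one of the two curves is stopped is at most $C\eps/(L2^iw)$.

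Summing over $i$, with probability at least $1-C\eps/(Lw)$ none of these events occurs, all the $x^i$ are tame, and $x^{k+1}$ satisfies the conclusion of Step 3. Then, up to and including the first of the times $T(x^i)$, all the curves are within $(4C_0+17)r<\Lambda r$ of $\gamma_u$. That first time is therefore $\tau$.
\end{proof}

\subsection{Random chains: proof of Theorem \ref{thm:holder}(i)}

\begin{Lemma}\label{lem:chain}
There is $C_1=C_1(N)$ such that the following holds for $L$ large. Let $y,z\in B_{2r}(\gamma_0)$, and let $x,x'$ be independent and uniformly distributed in $B_\eps(y)$ and $B_\eps(z)$. Then
\[
\P\big(\sfd(x_\tau,x'_\tau)\leq\sfd(y,z)+C_1\eps\big)\geq\tfrac9{10}.
\]
\end{Lemma}
\begin{proof}
Let $D:=\sfd(y,z)$. If $D<4\eps$, use Lemmas \ref{lem:pair} and \ref{lem:flow} with $\ell=7\eps$. Otherwise take $k\geq0$ with $2^{k+2}\eps\leq D<2^{k+3}\eps$. Since $N>6$, we can fix $\beta\in(\frac3N,\frac12)$.

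On a geodesic from $y$ to $z$, let $y_j$ and $z_j$ be the points at distance $(2^j-1)\eps$ from $y$ and from $z$ respectively, $0\leq j\leq k$. Around $y_j$ and $z_j$ take the balls of radius $w_j:=2^{\beta j}\eps\leq r$, and choose in all these balls independent uniformly distributed points. In the order $y_0,\dots,y_k,z_k,\dots,z_0$ they form a chain from $x$ to $x'$. The \emph{level} of a link is the smaller index of its two ends. There are at most two links of each level, and the centres of a link of level $j$ are at distance between $2^j\eps$ and $8\cdot2^j\eps$.

\emph{Initial length.} For a link $(p,p')$ put
\[
e:=\sfd(p,p')-\big(\sfd(y,p')-\sfd(y,p)\big)\geq0.
\]
The length of the chain is at most $D+2\eps+\sum e$. At level $0$ we have $e\leq C\eps$. At level $j\geq1$, since $e\geq0$, we may replace the two uniform distributions by the heat kernels of the same centres and scales, losing a factor $C$. Then \eqref{eq:lap}, applied in each variable, and \eqref{eq:cal} give
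\[
\E\,e\leq Cw_j^2/(2^j\eps)=C\eps\,2^{(2\beta-1)j}.
\]
This is summable because $\beta<\frac12$. So with probability at least $\frac{19}{20}$ the initial length is at most $D+(C_1-1)\eps$, where $C_1$ depends only on $N$.

\emph{Change of length.} Apply Lemma \ref{lem:pair} to a link of level $j$, with $w=w_j$ and $\ell=20\cdot2^j\eps\leq20r$. Its initial length is at most $12\cdot2^j\eps$, and
\[
\E\sup_{u\leq S}|d_u-d_0|\leq C\,\frac\eps L\,2^{(3-\beta N)j/2}.
\]
This is summable because $\beta N>3$. By Lemma \ref{lem:flow}, the probability that some vertex has $T<\tau$ is at most $\sum_jC\eps/(Lw_j)\leq C/L$. Thus, with probability at least $1-C/L$, every vertex has $T=\tau$ and the suprema add up to less than $\eps$. In that case no link reaches its $\ell$, so $S=\tau$ for all links, and the length of the chain grows by less than $\eps$.
\end{proof}

We can now conclude. By Lemma \ref{lem:chain} with $y=z$ and Fubini's theorem, for each $y\in B_{2r}(\gamma_0)$ there is a point $\mathsf A(y)$ such that $\sfd(x_\tau,\mathsf A(y))\leq C_1\eps$ for at least nine tenths of the $x\in B_\eps(y)$. Lemmas \ref{lem:chain} and \ref{lem:flow} then give
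\begin{equation}\label{eq:A}
\sfd(\mathsf A(y),\mathsf A(z))\leq\sfd(y,z)+3C_1\eps,\qquad\sfd(\mathsf A(\gamma_0),\gamma_\tau)\leq(C_1+4C_0)\eps.
\end{equation}
All our estimates are invariant under replacing $u$ by $\tau-u$ and $f$ by $-f$. So $\Phi_{-\tau}$ defines in the same way a map $\mathsf B$ on $B_{2r}(\gamma_\tau)$, satisfying the analogue of \eqref{eq:A}.

Let $y\in B_r(\gamma_0)$. Then $\mathsf A(y)\in B_{2r}(\gamma_\tau)$, because $\eps/r$ is small. At least half of the $x\in B_\eps(y)$ satisfy both $T(x)=\tau$ and $\sfd(x_\tau,\mathsf A(y))\leq C_1\eps$. Their trajectories, run backwards, form an $\eps$-family for the reversed problem, with zero error and $T\equiv\tau$.

Apply Lemma \ref{lem:pair}, with $\ell=(C_1+2)\eps$, to this family and to the backward trajectories issuing from $B_\eps(\mathsf A(y))$. For $L$ large, with positive probability three things happen together: the second curve is not stopped, it ends within $C_1\eps$ of $\mathsf B(\mathsf A(y))$, and the distance between the two curves stays below $\ell$. The first curve ends in $B_\eps(y)$. Hence
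\[
\sfd\big(\mathsf B(\mathsf A(y)),y\big)\leq(2C_1+3)\eps.
\]
The same holds for $\mathsf A\circ\mathsf B$ on $B_r(\gamma_\tau)$.

Together with \eqref{eq:A}, this shows that on $B_r(\gamma_0)$ the map $\mathsf A$ distorts distances by at most $C\eps$, and that its image is within Hausdorff distance $C\eps$ of $B_r(\gamma_\tau)$. Fixing $L=L(N)$ and returning to the original parameter, we obtain
\[
\sfd_{GH}\big(B_r(\gamma_s),B_r(\gamma_t)\big)\leq C\,r\,|t-s|^{1/(N-1)}.
\]
This proves Theorem \ref{thm:holder}(i). \qed

\end{document}
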